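\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\WM}{\mathrm{WM}}
\newcommand{\GW}{\mathrm{GW}}

\begin{document}
\title{Affine resolvable designs with new parameters and optimal multiply constant-weight codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A multiply constant-weight code (MCWC) with $m$ parts of length $n$ has at most $m(n-1)+1$ codewords once its distance exceeds the average distance of two words. For weight one, the codes meeting both this bound and the Johnson-type bound are the affine resolvable designs. Shrikhande conjectured that every such design has the parameters of an affine space or of a Hadamard $3$-design. In particular, a design with $q\ge3$ blocks in each parallel class would have a power of $q$ as its number of points. In this paper the conjecture is disproved for every prime power $q\geq3$. For even $q$, we show that designs with $uq^t$ points exist for all large $t$ if and only if $u\equiv1\pmod{q-1}$. For odd $q$, we obtain designs with $u^jq^t$ points for every $u$ coprime to $q-1$, where $j$ depends only on $q$. As consequences, we obtain new families of optimal MCWCs, saturated orthogonal arrays and symmetric designs.
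\end{abstract}

\section{Introduction}

Physically unclonable functions identify a device through its own physical characteristics. Multiply constant-weight codes (MCWCs) were introduced to make the response of one such function reliable \cite{CCD}. The words of an MCWC consist of $m$ parts of length $n$, each of weight $w$. A basic problem is to decide when the upper bounds on the size of these codes are attained.

Chee {\sl et al.} \cite{CKZZ} showed that the Johnson-type bounds are asymptotically tight when the weights and the distance are fixed. Wang {\sl et al.} \cite{WWSG} also studied the range in which the distance exceeds the average distance of two words. There they complemented the Johnson-type bound with the bound $m(n-1)+1$, which comes from spherical codes. They attained the Johnson-type bound by an infinite family built from $\alpha$-resolvable designs, but these codes have at most $n$ codewords.

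The extreme case, in which the two bounds coincide and are attained, contains an old problem of design theory. For $w=1$ such a code is equivalent to an {\it affine resolvable design} \cite{Bose,SZ}. We write $\AD(q,v)$ for such a design with $v$ points and $q$ blocks in each parallel class. There are two classical families. The hyperplanes of an affine space give an $\AD(q,q^t)$, and a Hadamard matrix of order $v$ gives an $\AD(2,v)$. Shrikhande conjectured that no other parameters occur (see \cite{Shr76,BJL}), and to the best of our knowledge no others have been found. We prove the following.

\begin{thm}\label{main}
Let $q\geq 3$ be a prime power and let $u$ be a positive integer.
\begin{enumerate}
\item Let $q$ be even. An $\AD(q,uq^t)$ exists for all sufficiently large $t$ if and only if $u\equiv 1\pmod{q-1}$.
\item Let $q$ be odd, and put $j=2\varphi(q-1)(q^2-1)$, where $\varphi$ is Euler's function. If $\gcd(u,q-1)=1$, then an $\AD(q,u^jq^t)$ exists for all sufficiently large $t$.
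\end{enumerate}
\end{thm}

For example, an $\AD(4,7\cdot4^t)$ and an $\AD(3,5^{16}\cdot 3^t)$ exist for all large $t$. The theorem has the following consequences.

\begin{itemize}
\item Shrikhande's conjecture fails for every prime power $q\ge3$. The number of points of an $\AD(q,v)$ is always coprime to $q-1$, and every integer coprime to $q-1$ divides the number of points of some $\AD(q,v)$.
\item For even $q$ the existence problem is solved up to a power of $q$. For $q=2$ the corresponding statement is Seberry's theorem on the asymptotic existence of Hadamard matrices \cite{Seb}; see \cite{EKLO} for a recent survey.
\item We obtain optimal MCWCs of size $m(n-1)+1$, orthogonal arrays meeting Rao's bound, and symmetric designs, whose parameters do not come from a finite geometry.
\end{itemize}

The proof views the design as an orthogonal decomposition of a space of functions. We first solve a relaxed problem, in which a parallel class may cover only some of the points and may carry signs. We then remove the signs, which is the main new step, and finally complete the partial classes. Several ingredients are classical. Gauss sums were used to replace signs by roots of unity by Butson \cite{But} and by de Launey and Dawson \cite{dLD}. The doubling of orthogonal matrices comes from the theory of orthogonal designs \cite{GS,Cra}. The completion step is modelled on constructions of Wallis \cite{Wal} and Kharaghani \cite{Kha}, and it uses a decomposition theorem of Keevash \cite{Kee}. The passage from integral to nonnegative solutions in Lemma~\ref{DF} follows Wilson \cite{Wil}.

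The paper is organized as follows. Section II gives definitions and the quoted results. Section III introduces coloring bases and completes them to designs. Section IV constructs signed bases, and Section V removes the signs. Section VI proves Theorem~\ref{main} and derives the optimal codes. Section VII concludes the paper.

\section{Definitions and Notations}

Throughout, $q\ge3$ is a power of a prime $p$, $F$ is the field of order $q$, $F^\times=F\setminus\{0\}$, and $\psi$ is a fixed nontrivial additive character of $F$. An {\it $F$-space} is a finite vector space over $F$, and a {\it form} is an $F$-linear map to $F$. A {\it $\{2,p\}$-number} is a positive integer with no prime factors other than $2$ and $p$. We write $[n]=\{1,\ldots,n\}$.

\subsection{Multiply Constant-weight Codes}

An MCWC$(m,n,d,w)$ is a binary code of length $mn$ and distance at least $d$, in which every word has weight $w$ in each of $m$ fixed parts of length $n$. Its largest possible size is denoted by $M(m,n,d,w)$.

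\begin{prop}[\cite{CCD,WWSG}]\label{johnson}
If $b=d-mw(n-w)/n>0$, then $M(m,n,2d,w)\leq\min\{d/b,\ m(n-1)+1\}$.
\end{prop}

\subsection{Design Theory}

A BIBD$(v,k,\lambda)$ is a family of $k$-subsets ({\it blocks}) of a $v$-set such that any two points lie in exactly $\lambda$ blocks. It is {\it symmetric} if it has $v$ blocks. It is {\it resolvable} if its blocks can be divided into {\it parallel classes}, each of which partitions the points. An $\AD(q,v)$, with $v>q$, is a resolvable BIBD with $q$ blocks in each class, in which blocks from different classes meet in $v/q^2$ points. By \cite{Bose} it has
\begin{equation}\label{classes}
m=\frac{v-1}{q-1}\ \text{ classes, and }\ \lambda=\frac{m-1}{q}.
\end{equation}

\subsection{Weighing Matrices}

A {\it weighing matrix} $\WM(n,k)$ is an $n\times n$ matrix $A$ over $\{0,\pm1\}$ with $AA^{T}=kI$. For complex variables $x_1,x_2,\ldots$, define
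\begin{equation}\label{OD}
O_1=(x_1),\qquad O_{R+1}=\begin{pmatrix}O_R& x_{R+1}I\\ \bar x_{R+1}I&-O_R^{*}\end{pmatrix}.
\end{equation}
Then $O_R$ has order $2^{R-1}$, and $O_RO_R^*=(|x_1|^2+\cdots+|x_R|^2)I$.Setting all variables equal to $1$ gives a $\WM(2^{k-1},k)$ for every $k$. A $\WM(r^2+r+1,r^2)$ exists for every prime $r$ \cite{WW}, so Kronecker products give a weighing matrix of odd order for every square weight. By direct sums, a $\WM(n,k)$ with $k$ a square therefore exists for all large $n$. We call $k$ {\it good} if a $\WM(n,k)$ exists with $n$ a power of $q$. Thus all squares are good, and all positive integers are good when $q$ is even.

Let $Y$ be an $n\times n$ matrix whose entries are blanks or elements of $F$. For $s\in F^\times$, form $\psi(sY)$ entrywise, with blanks replaced by $0$. We call $Y$ a {\it generalized weighing matrix} $\GW(n,k)$ if $\psi(sY)\psi(sY)^*=kI$ for all $s\in F^\times$. Each row and each column then has $k$ filled entries. The table of inner products on $F^d$ is a $\GW(q^d,q^d)$. Direct sums add the orders of matrices of equal weight. Kronecker products, in which entries are added in $F$, multiply both orders and weights.

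\subsection{Decomposition of Bipartite Graphs}

We need the following special case of the generalized partite decomposition theorem of Keevash. It is the case of graphs with two parts, and the required typicality holds because the host graph is almost complete.

\begin{thm}[Keevash {\cite[Section 7]{Kee}}]\label{keevash}
Fix a $K$-regular bipartite graph $H$ and a constant $C$. Let $G$ be a bipartite graph whose sides are sufficiently large and differ in size by a factor of at most $K$. Suppose that each vertex is adjacent to all but at most $C$ vertices of the other side. If $K$ divides every degree of $G$ and $|E(H)|$ divides $|E(G)|$, then $E(G)$ can be partitioned into copies of $H$, each with its left side in the left side of $G$.
\end{thm}

\section{Coloring Bases}

\subsection{The Connection with Designs}

For a finite set $V$, let $\C^V$ carry the standard inner product. Let $\one$ be the constant function $1$ and let $\C^V_0=\one^\perp$. By {\it $N$ copies} of a subspace $Z\subseteq\C^V$ we mean the subspace $\C^N\otimes Z$ of $\C^{[N]\times V}$.

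A {\it coloring} on $V$ is a map $f$ from a nonempty subset $\supp(f)\subseteq V$ to $F$ which takes every value equally often. Its {\it size} is $|\supp(f)|$. We extend the functions $\psi(sf)$, $s\in F^\times$, by zero to $V$. They are pairwise orthogonal, and we denote their span by $\langle f\rangle$. Note that $\langle cf\rangle=\langle f\rangle$ for $c\in F^\times$.

A {\it coloring basis} of $Z\subseteq \C^V$ is a family of colorings $f$ such that $Z$ is the orthogonal direct sum of the spaces $\langle f\rangle$. For example, if $W$ is an $F$-space, then the nonzero forms on $W$, taken up to scalars, are a coloring basis of $\C^W_0$. Pulling back along a map with fibers of equal size takes a coloring basis of a space to a coloring basis of its pullback.

\begin{prop}\label{design}
Let $|V|=v>q$. If $\C^V_0$ has a coloring basis whose members all have size $v$, then an $\AD(q,v)$ exists.
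\end{prop}

\begin{proof}
There are $m=(v-1)/(q-1)$ colorings. Take their color classes as blocks. The indicator of a class of $f$, minus $\one/q$, lies in $\langle f\rangle$. Hence classes of different colorings meet in $v/q^2$ points. Let $x\neq y$ lie in $\lambda_{xy}$ common blocks. The $(x,y)$ entry of the projection onto $\C_0^V$ is
\[
-\frac1v=\frac1v\sum_f\sum_{s\in F^\times}\psi\big(s(f(x)-f(y))\big)=\frac{q\lambda_{xy}-m}{v},
\]
so $\lambda_{xy}$ is constant.
\end{proof}

\begin{lem}[Merging]\label{merge}
Let $f_1,\ldots,f_n$ be colorings of size $\sigma$ with disjoint supports, and let $Y$ be a $\GW(n,k)$. Define $g_x=f_y+Y_{xy}$ on $\supp(f_y)$ whenever $Y_{xy}$ is filled. Then $g_1,\ldots,g_n$ have size $k\sigma$ and form a coloring basis of $\bigoplus_y\langle f_y\rangle$.
\end{lem}

\begin{proof}
We have $\psi(sg_x)=\sum_y\psi(sY)_{xy}\,\psi(sf_y)$, and $\psi(sY)/\sqrt k$ is unitary.
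\end{proof}

\subsection{A Supply of Generalized Weighing Matrices}

Let $\Gamma$ be a finite field of order $L$. Choose an irreducible polynomial $\alpha X^2+X+\alpha'$ over $\Gamma$; it suffices to rescale the minimal polynomial of an element of degree two and nonzero trace. For $i,j\in\{0,1\}$ and $y\in\Gamma^2$, put
\[
Q_{ij}(y)=y_1y_2+i\alpha y_1^2+j\alpha' y_2^2.
\]

\begin{lem}\label{gauss}
There are maps $\beta_{ij}:\Gamma^2\to\Gamma$ such that, for every nontrivial additive character $\chi$ of $\Gamma$,
\begin{align}
\sum_{y\in\Gamma^2}\chi\big(Q_{ij}(y)+y\cdot z\big)&=(-1)^{ij}L\,\chi(\beta_{ij}(z)),\label{g1}\\
\sum_{z\in\Gamma^2}\chi\big(\beta_{ij}(z)-y\cdot z\big)&=(-1)^{ij}L\,\chi(y_1y_2)\,\chi(\alpha y_1^2)^i\,\chi(\alpha' y_2^2)^j.\label{g2}
\end{align}
\end{lem}

\begin{proof}
The quadratic forms $Q_{00},Q_{01},Q_{10}$ are products of two independent linear factors. The form $Q_{11}$ is anisotropic, so it takes each nonzero value $L+1$ times. Hence $\sum_y\chi(Q_{ij}(y))=(-1)^{ij}L$. All four forms have nondegenerate polar forms. So for each $z$ there is a $y_z$ with $Q_{ij}(y)+y\cdot z=Q_{ij}(y+y_z)-Q_{ij}(y_z)$ for all $y$. Putting $\beta_{ij}(z)=-Q_{ij}(y_z)$ gives (\ref{g1}), and Fourier inversion gives (\ref{g2}).
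\end{proof}

\begin{lem}\label{supply}
If a $\WM(n,k)$ exists, then a $\GW(nq^a,kq^a)$ exists for all sufficiently large $a$.
\end{lem}

\begin{proof}
Let $A$ be the weighing matrix, with its negative entries at $(x_c,y_c)$, $c\in[r]$. Apply Lemma~\ref{gauss} with $\Gamma=F$. Index rows and columns by $[n]\times(F^2)^r$. When $A_{xy}\neq0$, put
\[
Y_{(x,z),(y,z')}=\sum_{c=1}^r\beta_{i_cj_c}(z_c-z'_c),
\]
where $i_c=1$ exactly when $x=x_c$, and $j_c=1$ exactly when $y=y_c$. Leave the other entries blank.

The characters of $(F^2)^r$ diagonalize all blocks of $\psi(sY)$ simultaneously. By (\ref{g2}), $\psi(sY)$ is unitarily similar to a direct sum of matrices $q^rDAD'$, with $D$ and $D'$ diagonal and unitary. So $Y$ is a $\GW(nq^{2r},kq^{2r})$. Kronecker products with a $\GW(q^d,q^d)$ give all larger exponents.
\end{proof}

\subsection{Completion}

\begin{prop}\label{complete}
Let $h>1$ be a good integer $u$ times a power of $q$, and let $N$ be a power of $q$. Suppose that $\C^N\otimes\C^h_0$ has a coloring basis in which every size has the form $(u/u')q^a$, with $u'$ a good divisor of $u$. Then an $\AD(q,uq^t)$ exists for all sufficiently large $t$.
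\end{prop}

\begin{proof}
Fix a large $i$ and put $K=hq^i$. Take a large power of $q$ of copies of the basis, and merge the copies of each coloring by Lemmas~\ref{merge} and~\ref{supply}. In this way we may assume that all sizes equal $K$. Lemma~\ref{supply} also gives a $\GW(n,K)$, say $Y$, with $n$ a power of $q$. Let $H$ be the bipartite graph of its filled positions, with the rows on the left.

Let $d$ be large. Taking further copies, we get a coloring basis $\B$ of $\C^{F^d}\otimes\C^h_0$ on $V=F^d\times[h]$. Put $W=F^{d-i}$, so that $|V|=K|W|$. We have $|\B|=q^d(h-1)/(q-1)$. If a point lies in the supports of $\rho$ members of $\B$, then the corresponding diagonal entry of the projection gives $\rho(q-1)/K=1-1/h$. Hence $\rho=q^i(h-1)/(q-1)$.

Enlarge $\B$ to a set $\X$ of size $q^i(h|W|-1)/(q-1)$ by adding $q^i(|W|-1)/(q-1)$ new symbols. Let $G$ be the complete bipartite graph between $\X$ and $V$, with the edges $fy$ removed for $f\in\B$ and $y\in\supp(f)$. The degrees in $G$ are
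\[
K(|W|-1)\ \text{ on }\B,\qquad K|W|\ \text{ on }\X\setminus\B,\qquad |\X|-\rho=K\,\frac{|W|-1}{q-1}\ \text{ on }V.
\]
Each vertex misses at most $K$ vertices of the other side, and $1\le |V|/|\X|\le q$. Since $n$ divides $|V|$, the number of edges is divisible by $nK$. By Theorem~\ref{keevash}, $G$ decomposes into copies of $H$.

Each $y\in V$ lies in $(|W|-1)/(q-1)$ copies. Assign to them bijectively the nonzero forms on $W$, up to scalars, regarded as colorings with support $\{y\}\times W$. For each copy of $H$, merge its $n$ assigned colorings by means of $Y$. Each left vertex $x$ of the copy receives a coloring with support $S\times W$, where $S$ is its neighborhood in that copy. These colorings form a basis of $\C^V\otimes\C^W_0$. In addition, let each $f\in\B$ receive its own pullback to $V\times W$.

Now every $x\in\X$ has received $|W|$ colorings of equal size, whose supports partition $V\times W$. Merge them by a $\GW(|W|,|W|)$. We obtain colorings of full support which form a basis of
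\[
(\C^{F^d}\otimes\C^h_0\otimes\one)\oplus(\C^V\otimes\C^W_0).
\]
The nonzero forms on $F^d$, up to scalars, extend it to a basis of $\C_0^{V\times W}$. Proposition~\ref{design} gives an $\AD(q,hq^{2d-i})$. Two consecutive values of $i$ cover all large exponents.
\end{proof}

\section{Signed Bases}

A {\it signed coloring of weight $K$} on $V$ is a collection $x$ of $K$ {\it terms} $e=(f_e,\varepsilon_e)$. Here $\varepsilon_e=\pm1$, and the $f_e$ are colorings of size $q$ with disjoint supports. Put
\[
\tau_{x,s}=\sum_{e\in x}\varepsilon_e\,\psi(sf_e)\qquad(s\in F^\times).
\]
A {\it signed basis of weight $K$} of $Z$ is a family of such signed colorings for which the vectors $\tau_{x,s}$ form an orthogonal basis of $Z$. A coloring of size $qk$ splits into $k$ colorings of size $q$, and we use this without comment.

In the next two subsections, $h=uq^4$ with $u\equiv1\pmod{q-1}$. If $q$ is odd, we assume also that $u$ is a square and $u\equiv1\pmod{2(q-1)}$. In that case $h\equiv1$ both modulo $8$ and modulo $2(q-1)$. We put $k=h/q$.

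\subsection{Relative Difference Families}

Let $G=\Z_{h-1}$, and let $G_0$ be its subgroup of order $q-1$. The index of $G_0$ is $k+(k-1)/(q-1)\geq k+2$. Call $D\subseteq G$ a {\it base block} if it consists of $k$ elements in distinct cosets of $G_0$.

\begin{lem}\label{DF}
For all sufficiently large $R$ there are base blocks $D_1,\ldots,D_R$, not necessarily distinct, whose differences cover each element of $G\setminus G_0$ exactly $Rk/q$ times.
\end{lem}

\begin{proof}
The set $G\setminus G_0$ contains no involution. Let $P$ be the set of its pairs $\{x,-x\}$, so that $(k/q)|P|=\binom k2$. Let $\partial D\in\Z^P$ count the unordered pairs in $D$ by their difference. We claim that
\begin{equation}\label{integral}
(k/q)\one=\sum_Dc_D\,\partial D\quad\text{for some integers }c_D.
\end{equation}
By duality it suffices to consider an even function $\theta:G\setminus G_0\to\mathbb R/\Z$ with $\sum_{\{a,b\}\subseteq D}\theta(a-b)=0$ for every base block $D$, and to show that $(k/q)\sum_P\theta=0$.

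Suppose that $x,x+d,y,y+d\notin G_0$. Choose $k-2$ elements in distinct cosets, avoiding the cosets of $0,d,-x,-y$. Adjoining one of $0,d$ and one of $-x,-y$ gives four base blocks. The alternating sum of their four relations is
\[
\theta(x+d)-\theta(x)=\theta(y+d)-\theta(y).
\]
Denote this common value by $\eta(d)$. As $G_0$ has more than three cosets, $\eta$ is a homomorphism. Thus $\theta=c+\eta$ for a constant $c$, and $2\eta=0$ because $\theta$ is even.

If $\eta\ne0$, then $q$ is odd and $\eta(x)=x/2$. The sum of $\eta$ over the pairs in $D$ is then $(k-1)\sum_{a\in D}\eta(a)=0$, since $k$ is odd. Moreover $G_0$ has even index, so $P$ contains $(h-1)/4$ pairs of odd residues. This number is even, so $\sum_P\eta=0$. In all cases we get $\binom k2c=0$ and $(k/q)\sum_P\theta=\binom k2c=0$. This proves (\ref{integral}).

Summing coordinates in (\ref{integral}) gives $\sum_Dc_D=1$. Let $R_0$ be the number of base blocks. Any two elements in distinct cosets lie in the same number of base blocks, so $\sum_D\partial D=R_0(k/q)\one$. Write $R=aR_0+b$ with $0\le b<R_0$, and take each $D$ exactly $a+bc_D$ times. These multiplicities are nonnegative when $R$ is large.
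\end{proof}

\subsection{The Basic Construction}

\begin{prop}\label{basic}
For all sufficiently large $R$, the space $\C^{2^{R-1}}\otimes\C_0^h$ has a signed basis of weight $Rk$.
\end{prop}

\begin{proof}
Write $G$ multiplicatively and identify $G_0$ with $F^\times$. Let $G$ act on the $h$-set $U=G\cup\{\infty\}$ by multiplication, fixing $\infty$. A base block $D$ defines a coloring $f_D$ of size $h$, which equals $c$ on $cD$ for $c\in F^\times$ and equals $0$ elsewhere. It satisfies $f_D(sy)=sf_D(y)$ for $s\in F^\times$.

Take $D_1,\ldots,D_R$ from Lemma~\ref{DF}. A nonzero entry of the matrix $O_R$ in (\ref{OD}), in position $(i,j)$, is $\varepsilon_{ij}x_c$ or $\varepsilon_{ij}\bar x_c$. Put $D_{ij}=D_c$ or $D_{ij}=D_c^{-1}$ accordingly. For $g\in G$, define a function on $[2^{R-1}]\times U$ by
\[
\tau_{i,g}(j,y)=\varepsilon_{ij}\,\psi\big(f_{D_{ij}}(gy)\big),
\]
with value $0$ when the $(i,j)$ entry is zero. For fixed $i$ and $g$, the functions $\tau_{i,sg}$, $s\in F^\times$, are the vectors of one signed coloring of weight $Rk$. All $2^{R-1}(h-1)$ functions $\tau_{i,g}$ lie in $\C^{2^{R-1}}\otimes\C_0^U$. It remains to show that they are orthogonal.

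Let $\chi$ be a character of $G$, and write $\chi(D)=\sum_{g\in D}\chi(g)$. For every base block $D$,
\[
\sum_{g\in G}\chi(g)\,\psi\big(f_D(gy)\big)=\chi(D)\,e_\chi(y),
\]
where $e_\chi\in\C^U$ does not depend on $D$. Indeed, $e_1$ equals $-1/k$ on $G$ and $(h-1)/k$ at $\infty$. For $\chi\neq1$, the function $e_\chi$ vanishes at $\infty$, and on $G$ it equals
\[
e_\chi(y)=\overline{\chi(y)}\sum_{c\in F^\times}\chi(c)\big(\psi(c)-1\big).
\]
The $e_\chi$ are pairwise orthogonal. The modulus of a Gauss sum and Lemma~\ref{DF} give the following values.
\[
\begin{array}{l|c|c}
 &\|e_\chi\|^2/(h-1)&\sum_c|\chi(D_c)|^2\\ \hline
\chi\text{ nontrivial on }F^\times&q&Rk\\
\chi\neq1\text{ trivial on }F^\times&q^2&Rk/q\\
\chi=1&h/k^2&Rk^2
\end{array}
\]
In each row the product is $Rh$.

The vector $\sum_g\chi(g)\tau_{i,g}$ is the tensor product of $e_\chi$ with row $i$ of $O_R$, evaluated at $x_c=\chi(D_c)$. These vectors are therefore orthogonal and of equal length. By Fourier inversion, so are the $\tau_{i,g}$.
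\end{proof}

\subsection{Odd Characteristic}

Proposition~\ref{complete} needs the number of copies to be a power of $q$, whereas Proposition~\ref{basic} gives a power of $2$. For odd $q$ we find the extra copies inside a larger set.

\begin{prop}\label{odd}
Let $q$ be odd, let $h$ be as above, and put $r=q^2-1$ and $U=[h]^r\times F^2$. For all sufficiently large $R$ there are a power $N$ of $q$ and an orthogonal decomposition $\C^N\otimes\C_0^U=Z\oplus Z'$ such that $Z$ has a signed basis of weight $Rh^rq$, and $Z'$ has a coloring basis with sizes $q^2$ and $hq^2$.
\end{prop}

\begin{proof}
A {\it blow-up of ratio $b$} is the pullback of $\C^h_0$ along a $b$-to-one map from a subset of the points onto $[h]$, extended by zero.

The zero-sum functions on a product set have a standard orthogonal decomposition. For each coordinate, and each choice of values of the earlier coordinates, take the zero-sum functions which are supported on that choice and depend only on the given coordinate. This splits $\C^U_0$ into $J=1+h+\cdots+h^{r-1}$ blow-ups, together with copies of $\C_0^{F^2}$. Alternatively, we may exchange the last two coordinates within one subset $\{y\}\times[h]\times F^2$. We then get $J+q^2-1$ blow-ups. In both cases the rest of the space has a coloring basis with sizes $q^2$ and $hq^2$. Put $B=h^{r-1}q^2$. For every ratio $b$ that occurs, $B/b$ is a square, because $h$ is a square.

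Take $N_1$ copies of $U$, where $N_1$ is a large power of $q$, and use the second decomposition in $c$ of them. There are $N_1J+c(q^2-1)$ blow-ups in total. If $2^a$ divides $r$, then $J$ is divisible by $\prod_{i<a}(h^{2^i}+1)$ and hence by $2^a$. So we can choose $c<2^{R-1}$ to make the total divisible by $2^{R-1}$. List the blow-ups copy by copy, and deal them cyclically into groups of $2^{R-1}$. As $N_1$ is large, the members of a group lie in different copies of $U$.

Let $n$ be a power of $q$ such that a $\WM(n,B/b)$, say $A_b$, exists for each ratio $b$. Take $n$ copies of everything, so that $N=nN_1$. Consider a group whose members have maps $\pi_i$ and ratios $b_i$. Define a linear map on $\C^n\otimes\C^{2^{R-1}}\otimes\C^h_0$ by
\[
\delta_a\otimes\delta_i\otimes\phi\ \longmapsto\ \sum_{a'=1}^n(A_{b_i})_{aa'}\,\delta_{a'}\otimes(\phi\circ\pi_i),
\]
where the $\delta$'s are standard basis vectors. This map multiplies inner products by $B$, and its image is the sum of the $n$ copies of the group. It takes each term to a sum of $B$ terms, and it preserves disjointness of supports within a signed coloring. It therefore takes $n$ copies of the basis in Proposition~\ref{basic} to a signed basis of weight $RkB=Rh^rq$. Let $Z$ be the sum of the images over all groups.
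\end{proof}

\section{Removing the Signs}

The function $-\psi(sf)$ is not a coloring, but by (\ref{g1}) it is proportional to an average of functions $\psi(s(f+c))$. We shall replace each signed coloring by a family of colorings which reproduces it on average. The deviations from the average will lie in new coordinates. We first build arrays which make these deviations orthogonal and give them any prescribed length.

\subsection{Arrays with a Prescribed Mean}

Let $\Delta$ be an $F$-space. An {\it array over $\Delta$} is a square matrix $X$ whose entries are blanks or maps $\Delta\to F$. For $s\in F^\times$ and a form $\ell$ on $\Delta$, define a complex matrix by
\[
\widehat X(s,\ell)_{xy}=\frac1{|\Delta|}\sum_{z\in\Delta}\psi\big(s(X_{xy}(z)-\ell(z))\big),
\]
with $0$ in the blank positions. In the filled positions we then have
\begin{equation}\label{inversion}
\psi\big(sX_{xy}(z)\big)=\sum_\ell\widehat X(s,\ell)_{xy}\,\psi(s\ell(z)).
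\end{equation}
We call $\widehat X(s,0)$ the {\it mean} of $X$. Let $\Lambda$ be a set of nonzero forms. We call $X$ a {\it $(\Lambda,\nu)$-array} if, for all $s\in F^\times$,
\[
\widehat X(s,\ell)\widehat X(s,\ell)^*=\nu I\ \text{ for }\ell\in\Lambda,\qquad \widehat X(s,\ell)=0\ \text{ for }\ell\notin\Lambda\cup\{0\}.
\]
Finally, let $\Phi_s=q^{-1}\big(\psi(s\det(a,a'))\big)_{a,a'\in F^2}$. This matrix is unitary and Hermitian.

\begin{prop}\label{arrays}
For every positive integer $K$ there are $\Delta$, $\Lambda$, a $\{2,p\}$-number $n_1$, and two $(\Lambda,K)$-arrays $X_+,X_-$ over $\Delta$, with rows and columns indexed by $F^2\times[n_1]$, such that $X_\pm$ has mean $\pm\Phi_s\otimes I$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the field of order $q^2$. Put $\Delta_c=\Gamma\times(\Gamma^2)^c$, and let $\Lambda_c$ consist of the forms on $\Delta_c$ which are nonzero on the first factor.

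{\it Step 1: initial arrays.} Identify $\Gamma$ with $F^2$ as an $F$-space, and let $Q$ be one of the quadratic forms $Q_{00},Q_{11}$ over $F$. Consider the array with entries
\[
z\mapsto Q(z)+\det(a,a')\qquad(a,a'\in F^2).
\]
By (\ref{g1}) it is a $(\Lambda_0,1)$-array, with mean $\Phi_s$ or $-\Phi_s$ respectively. Next let $Y_0$ be indexed by the $q^2$ forms on $\Gamma$, with entry $\ell-\ell'$ in position $(\ell,\ell')$ and a blank diagonal. Its transform at a nonzero form is a permutation matrix. So $Y_0$ is a $(\Lambda_0,1)$-array of mean zero.

{\it Step 2: twisting.} Take the maps $\beta_{ij}$ of Lemma~\ref{gauss} for the field $\Gamma$. Given an array $X$ over $\Delta_c$, define an array $X^{ij}$ over $\Delta_{c+1}$ by replacing each entry $\phi$ with
\[
(z,z',z'')\mapsto\phi\big(z+\beta_{ij}(z''),z'\big),\qquad z\in\Gamma,\ z'\in(\Gamma^2)^c,\ z''\in\Gamma^2.
\]
Write a form on $\Delta_{c+1}$ as $\ell(z,z')+\ell''(z'')$, and put $\chi(z)=\psi(s\ell(z,0))$. The transform of $X^{ij}$ at this form is $\widehat X(s,\ell)$ multiplied by
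\[
q^{-4}\sum_{z''\in\Gamma^2}\chi(\beta_{ij}(z''))\,\psi(-s\ell''(z'')).
\]
If $\ell\notin\Lambda_c$, then $\chi$ is trivial, and this factor is $1$ for $\ell''=0$ and $0$ otherwise. If $\ell\in\Lambda_c$, then $\psi(s\ell''(z''))=\chi(y\cdot z'')$ for some $y\in\Gamma^2$. By (\ref{g2}) the factor is then $(-1)^{ij}q^{-2}\rho_i\sigma_j$, where $|\rho_i|=|\sigma_j|=1$.

In particular, twisting turns a $(\Lambda_c,\nu)$-array into a $(\Lambda_{c+1},q^{-4}\nu)$-array with the same mean. Twist $Y_0$ a total of $c$ times, and take the Kronecker product with a $\GW(n,\omega)$. This gives a $(\Lambda_c,q^{-4c}\omega)$-array of mean zero and order $q^2n$.

{\it Step 3: addition.} For an array $X$, let $X^*$ be its transpose with each entry $\phi(z)$ replaced by $-\phi(-z)$. Its transform is $\widehat X(s,\ell)^*$. Let $X$ be a $(\Lambda_c,\nu)$-array of mean $\pm\Phi_s\otimes I$, and let $Y$ be a $(\Lambda_c,\nu')$-array of mean zero. Form the array
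\begin{equation}\label{addition}
\begin{pmatrix}(X\otimes I)^{00}&(I\otimes Y)^{01}\\ (I\otimes Y^*)^{10}&(X^*\otimes I)^{11}\end{pmatrix},
\end{equation}
where a product with $I$ means a direct sum of copies, placed as in the Kronecker product. At a form in $\Lambda_{c+1}$, its transform is, up to diagonal unitary factors on the two sides,
\[
q^{-2}\begin{pmatrix}\widehat X\otimes I&I\otimes\widehat Y\\ I\otimes\widehat Y^*&-\widehat X^*\otimes I\end{pmatrix}.
\]
The two block rows are orthogonal because $\widehat X\otimes I$ commutes with $I\otimes\widehat Y$. So (\ref{addition}) is a $(\Lambda_{c+1},q^{-4}(\nu+\nu'))$-array. The minus sign does not appear at the zero form. Since $\Phi_s$ is Hermitian, the mean is again $\pm\Phi_s\otimes I$.

{\it Step 4: iteration.} Call $\omega$ {\it available} if a $\GW(n,\omega)$ exists with $n$ a $\{2,p\}$-number. The numbers $0$ and $1$ are available. By Lemma~\ref{supply}, so is $kq^a$ for each $k$ and all large $a$. Start from either of the first two arrays of Step 1, and apply Step 3 a total of $c$ times, using available numbers $\omega_1,\ldots,\omega_c$. We get a $(\Lambda_c,\nu)$-array with the required mean and order, where
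\[
\nu=q^{-4c}(1+\omega_1+\cdots+\omega_c).
\]
Fix $a$ such that $(q^8-1)q^{8i}$ is available for all $i\geq a$. For large even $c$,
\[
q^{4c}K-1=(K-1)q^{4c}+\sum_{i=a}^{c/2-1}(q^8-1)q^{8i}+(q^{8a}-1)\cdot1.
\]
The right side is a sum of at most $c/2+q^{8a}\le c$ available numbers. Padding with zeros gives $\nu=K$.
\end{proof}

\subsection{The Lifting Construction}

\begin{prop}\label{lift}
Let $Z\subseteq\C^V$ have a signed basis of weight $K$, where $K$ is odd if $q$ is odd. Suppose that a $\GW(n_0,qK)$ exists with $n_0$ a power of $q$. Then there are a power $N$ of $q$ and an $F$-space $W$ such that
\begin{equation}\label{target}
\C^N\otimes\big((Z\otimes\one)\oplus(\C^V\otimes\C_0^W)\big)
\end{equation}
has a coloring basis in which every size has the form $q^a$ or $Kq^a$.
\end{prop}

\begin{proof}
Put $K'=qK$, and let $Y$ be the given $\GW(n_0,K')$. Take $\Delta,\Lambda,n_1,X_\pm$ from Proposition~\ref{arrays}, applied to $K'$. Let $X_0$ be the direct sum of $q^2$ copies of the array over $F$ with entries $z\mapsto z+Y_{ij}$. It is an $(\{\mathrm{id}\},K')$-array of mean zero, indexed by $F^2\times[n_0]$.

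{\it Step 1: adjusting the numbers of terms.} Pull the signed basis back to $V\times F$, so that its weight becomes $K'$. The colorings $(y,z)\mapsto z$ with supports $\{y\}\times F$ form a basis of $\C^V\otimes\C_0^F$. We call them {\it spare}. Take $N_1$ copies of everything, where $N_1$ is a large power of $q$.

Merging $n_0$ spare colorings by $Y$ gives $n_0$ colorings of size $qK'$. We may regard them as signed colorings of weight $K'$, with all signs $+1$ or with all signs $-1$. Adjoining them to the signed basis adds $n_0K'$ terms of a chosen sign.

We use this to make the number of terms of each sign divisible by $n_1$. As $N_1$ is large, both numbers are already divisible by the $p$-part of $n_1$, which suffices for even $q$. For odd $q$ the number $n_0K'$ is odd. By the Chinese remainder theorem, fewer than $n_1$ additions for each sign then suffice. Denote the enlarged signed basis by $\X$. Its cardinality is a multiple of $n_0$.

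{\it Step 2: auxiliary terms.} For $x\in\X$ let $W_x=\Delta^{K'}$, with one factor for each term $e$ of $x$. Let $\pi_e:W_x\to\Delta$ be the projection, and put $\Lambda_e=\Lambda$. For each nonzero form on $W_x$ which is not one of the forms $\ell\circ\pi_e$ with $\ell\in\Lambda$, add to $x$ an auxiliary term $e$. Its map $\pi_e:W_x\to F$ is that form, and we put $\Lambda_e=\{\mathrm{id}\}$ and $\varepsilon_e=0$. Its coloring $f_e$ has size $q$ and is disjoint from the other terms of $x$, which is possible since $N_1$ is large. The vectors $\tau_{x,s}$ are unchanged, and we have the following property.

\begin{itemize}
\item[(A)] Every nonzero form on $W_x$ equals $\ell\circ\pi_e$ for exactly one pair $e\in x$, $\ell\in\Lambda_e$.
\end{itemize}

{\it Step 3: batches.} Terms of different members of $\X$ are regarded as distinct. Partition the terms of sign $+1$ into {\it batches} of size $n_1$, and do the same for sign $-1$. Partition the auxiliary terms into batches of size $n_0$. This is possible because every $x$ has the same number of them.

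Choose a power $N_2$ of $q$ and residues $d_e\in\Z_{N_2}$, one for each term, such that the differences $d_{e'}-d_e$ with $e\ne e'$ are distinct and nonzero. Distinct powers of $2$ will do when $N_2$ is large. Take copies of everything, indexed by $\Z_{N_2}$. For each old batch $B$ and each $c\in\Z_{N_2}$, form a new batch by taking each $e\in B$ from copy $c+d_e$.

We now write $V'$ for the whole point set, $\X$ for the whole signed basis, and $B(e)$ for the new batch containing $e$. The choice of the $d_e$ gives the following property.

\begin{itemize}
\item[(B)] For each $x\in\X$, the supports of the colorings $f_{e'}$ are pairwise disjoint as $(e,e')$ runs over the pairs with $e\in x$ and $e'\in B(e)$.
\end{itemize}

Indeed, the terms with $e'=e$ are the terms of $x$, and the others lie in pairwise different copies, none of which contains $x$.

{\it Step 4: the colorings.} For a batch $B$, let $X_B$ be $X_+$, $X_-$ or $X_0$ according to its sign. Index this array by $F^2\times B$, and let $\Delta_B$ be its underlying space. Put $W'=\prod_B\Delta_B$, with coordinates $w_B$. For $x\in\X$, $a\in F^2$ and $\eta\in W_x$, define a partial map on $V'\times F^2\times W'$ by
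\begin{equation}\label{g}
g_{x,a,\eta}(y,a',w)=f_{e'}(y)+(X_B)_{(a,e),(a',e')}\big(w_B-\pi_e\eta\big)
\end{equation}
whenever $e\in x$, $e'\in B=B(e)$, $y\in\supp(f_{e'})$ and the entry of $X_B$ is filled. This is well defined by (B). It is a coloring because each $f_{e'}$ takes every value once.

For a term $e'$ in a batch $B$, and for $a'\in F^2$ and $\ell\in\Lambda_{e'}$, let $h_{e',a',\ell}$ be the coloring $f_{e'}(y)+\ell(w_B)$ with support $\supp(f_{e'})\times\{a'\}\times W'$. These colorings belong to a coloring basis $\B$ of $\C^{V'\times F^2}\otimes\C_0^{W'}$, built as follows. Consider each nonzero form $\lambda$ on $W'$, up to scalars. If $\lambda$ depends on a single coordinate $w_B$, take the $q$ colorings $\lambda$ and $f_{e'}+c\lambda$, $c\in F^\times$, on each of the disjoint sets $\supp(f_{e'})\times\{a'\}\times W'$ with $e'\in B$. On every set $\{(y,a')\}\times W'$ not covered in this way, take $\lambda$ itself. The sizes in $\B$ are $|W'|$ and $q|W'|$.

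{\it Step 5: orthogonality.} For a form $\xi$ on $W_x$ and $s\in F^\times$, put
\[
\gamma_{x,a,\xi,s}=\frac1{|W_x|}\sum_{\eta\in W_x}\psi(s\xi(\eta))\,\psi(sg_{x,a,\eta}).
\]
Expand (\ref{g}) by means of (\ref{inversion}). For $\xi=0$ only the means survive, and
\begin{equation}\label{meanpart}
\gamma_{x,a,0,s}=\tau_{x,s}\otimes(\text{row }a\text{ of }\Phi_s)\otimes\one.
\end{equation}
For $\xi\neq0$, write $\xi=\ell\circ\pi_e$ as in (A), and put $B=B(e)$. Only this pair $(e,\ell)$ contributes, and
\begin{equation}\label{restpart}
\gamma_{x,a,\xi,s}=\sum_{a'\in F^2}\sum_{e'\in B}\widehat X_B(s,\ell)_{(a,e),(a',e')}\,\psi(sh_{e',a',\ell}).
\end{equation}
The vectors (\ref{meanpart}) are orthogonal and have squared length $qK'|W'|$. They span $\langle\X\rangle\otimes\C^{F^2}\otimes\one$, where $\langle\X\rangle$ is the span of the $\tau_{x,s}$.

For fixed $B$, $\ell$ and $s$, every row of $\widehat X_B(s,\ell)$ occurs exactly once in (\ref{restpart}), and this matrix is $\sqrt{K'}$ times a unitary matrix. So the vectors (\ref{restpart}) are also orthogonal and have squared length $qK'|W'|$. They span the sum of the spaces $\langle h_{e',a',\ell}\rangle$, and they are orthogonal to the vectors (\ref{meanpart}).

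Thus all the vectors $\gamma_{x,a,\xi,s}$ are orthogonal and of equal length. By Fourier inversion, the vectors $\psi(sg_{x,a,\eta})$ are orthogonal and have the same span. Each $g_{x,a,\eta}$ has size $qK'|W'||W_x|$.

Finally, take the colorings $g_{x,a,\eta}$, the members of $\B$ other than the $h_{e',a',\ell}$, and the unused spare colorings pulled back to each set $V'\times\{a'\}\times W'$. They form a coloring basis of (\ref{target}), with $N=N_1N_2q^2$ and $W=F\times W'$.
\end{proof}

\section{Affine Resolvable Designs and Optimal Codes}

\subsection{Proof of Theorem~\ref{main}}

Let $q$ be even. The condition $u\equiv1\pmod{q-1}$ is necessary by (\ref{classes}). Assume that it holds, and put $h=uq^4$. Take $R$ to be a large power of $q$. By Proposition~\ref{basic}, after taking copies, $Z=\C^{N'}\otimes\C^h_0$ has a signed basis of weight $K=Rh/q$, where $N'$ is a power of $q$. Since $u$ is good and $R$ is large, Lemma~\ref{supply} provides the matrix required in Proposition~\ref{lift}. That proposition gives a coloring basis of $\C^{NN'}\otimes\C_0^{[h]\times W}$, with sizes of the forms $q^a$ and $uq^a$. Proposition~\ref{complete} now gives an $\AD(q,uq^t)$ for all large $t$.

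Let $q$ be odd and $\gcd(u,q-1)=1$. Put $u_0=u^{2\varphi(q-1)}$. This is an odd square, and $u_0\equiv1\pmod{2(q-1)}$ because $\varphi(2(q-1))=2\varphi(q-1)$. Apply Proposition~\ref{odd} with $h=u_0q^4$ and with $R$ a large power of $q$. The weight $K=Rh^{q^2-1}q$ is odd, and it equals the square $u^j$ times a large power of $q$. By Lemma~\ref{supply}, Proposition~\ref{lift} applies to $Z$.

Adjoin the pullbacks of the copies of the basis of $Z'$. We obtain a coloring basis of $\C^{N''}\otimes\C_0^{U\times W}$, where $N''$ is a power of $q$ and $|U\times W|$ is $u^j$ times a power of $q$. Its sizes have the forms $q^a$, $u_0q^a$ and $u^jq^a$. The numbers $u^j$, $u^j/u_0$ and $1$ are squares, and hence good. Proposition~\ref{complete} gives an $\AD(q,u^jq^t)$ for all large $t$. \qed

\subsection{Consequences}

In the next two corollaries, $v$ is the number of points of any design in Theorem~\ref{main}, and $m=(v-1)/(q-1)$.

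\begin{cor}
We have $M(m,q,2v/q,1)=m(q-1)+1$. More generally, if a symmetric BIBD$(q,w,\lambda)$ exists with $w<q$, then
\[
M\big(m,q,2(w-\lambda)v/q,w\big)=m(q-1)+1.
\]
\end{cor}

\begin{proof}
For each point of the $\AD(q,v)$, list the block containing it in each parallel class. By (\ref{classes}), two lists differ in $m-(m-1)/q=v/q$ places. Replace the $q$ symbols by the incidence vectors of the blocks of the symmetric design, or by unit vectors when $(w,\lambda)=(1,0)$. This gives an MCWC with $v$ codewords and distance $2d$, where $d=(w-\lambda)v/q$. Since $w-\lambda=w(q-w)/(q-1)$, we have $b=d/v$ in Proposition~\ref{johnson}. So both upper bounds equal $v$.
\end{proof}

\begin{cor}
There is an orthogonal array of strength two with $v$ runs and $m$ factors at $q$ levels, which meets Rao's bound. There is also a symmetric
\[
\mathrm{BIBD}\Big((m+1)v,\ \frac{mv}{q},\ \frac{(m-1)v}{q^2}\Big).
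\]
\end{cor}

\begin{proof}
The lists in the previous proof are the runs of the array. Wallis \cite{Wal} showed that an affine resolvable BIBD$(v,k,\lambda)$ with $m$ classes gives a symmetric BIBD$((m+1)v,mk,\lambda k)$.
\end{proof}

\section{Conclusions}

We have constructed affine resolvable designs with nonclassical parameters for every prime power $q\ge3$. This disproves Shrikhande's conjecture, and it gives optimal MCWCs which meet the Johnson-type and spherical bounds simultaneously. For even $q$, the trivial congruence is the only obstruction once the number of points is multiplied by a large power of $q$.

Three problems remain. For odd $q$ our result is not a complete classification. Shrikhande's conditions \cite{Shr53} force $v$ or $v/q$ to be a square, so the exponent $j$ cannot be replaced by $1$, but we have not shown that those conditions suffice. The exponents $t$ given by the proof are very large, and the smallest nonclassical example is unknown. Finally, the method does not decide whether an $\AD(q,v)$ can exist when $q$ is not a prime power.

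\end{document}
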